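\documentclass[12pt]{article}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bg}{{\boldsymbol{\gamma}}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Phonon Spectrum of Dilute Bose Gases\\ in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the low lying spectrum of the three-dimensional Bose gas at fixed density. For every repulsive potential of finite range, hard spheres included, and every sufficiently small density $\rho$, the excitation energies on a torus of side $L$, multiplied by $L$, converge to those of free phonons, with the correct multiplicities and momenta. In particular the spectral gap is asymptotic to $2\pi c_s/L$. The velocity $c_s$ equals the thermodynamic speed of sound, and it is asymptotic to Bogoliubov's value $\sqrt{16\pi\mathfrak a\rho}$ as $\rho\to0$.
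\end{abstract}

\section{Introduction}
Let $V:\R^3\to[0,\infty]$ be measurable, radial and compactly supported, with scattering length
\[
\mathfrak a:=\frac1{8\pi}\inf_{w\in H^1(\R^3)}\int\big(2|\nabla w|^2+V(1-w)^2\big)>0 .
\]
Hard spheres are allowed. We consider $N$ bosons on the torus $(\R/L\Z)^3$ with the Hamiltonian
\[
H_{N,L}:=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}V(x_i-x_j),
\]
defined by its quadratic form, and the total momentum $P:=-i\sum_j\nabla_{x_j}$. The eigenvalues, counted with multiplicity, are $E_{N,L}=E^{(1)}_{N,L}\le E^{(2)}_{N,L}\le\dots$. We use the standard fact that, at low density, $e(\rho):=\lim E_{N,L}/L^3$ exists in the thermodynamic limit $L\to\infty$, $N/L^3\to\rho$, and is convex; see \cite{Ru}, and \cite{BBCOS} for the change of boundary conditions.

Bogoliubov \cite{B} predicted that the excitation energies are sums of the numbers $\sqrt{|p|^4+16\pi\mathfrak a\rho|p|^2}$ with $p\in\frac{2\pi}L\Z^3$. Repulsion should therefore raise the gap from order $L^{-2}$ to order $L^{-1}$. His theory has been verified in the mean-field regime \cite{S,LNSS,DN}, in the Gross-Pitaevskii regime $L=N$ \cite{BBCS}, and for $L=N^{1-\kappa}$ with small $\kappa$ \cite{BCS}. Brooks \cite{Br} reached all $\kappa<\frac18$. In these results the density or the coupling vanishes as $N\to\infty$, whereas a fixed density corresponds to $\kappa=\frac23$.

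In the thermodynamic limit, low density expansions are known for the energy \cite{LY,YY,FS,BBCOS} and the free energy \cite{HHNST}, and Bose-Einstein condensation has recently been proved \cite{O}. The errors in these expansions are proportional to $L^3$, so they do not resolve individual eigenvalues. The spectrum at fixed density has been the subject of conjectures \cite{CDZ} and of perturbation theory \cite{Be,DP}, and the constructive program \cite{BFKT} controls a small field flow for lattice bosons. To our knowledge, no lower bound on the gap by any power of $L$ was known.

Our main result identifies the entire spectrum on the scale $L^{-1}$. A \emph{phonon configuration} is a finitely supported family $n_k\in\mathbb N_0$, indexed by $k\in2\pi\Z^3\setminus\{0\}$. Its energy is $\sum n_k|k|$ and its momentum is $\sum n_kk$. Let $0=\lambda^{(1)}<\lambda^{(2)}\le\dots$ list these energies with multiplicity.

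\begin{thm}\label{Th:Spectrum}
There is a $\rho_0>0$, depending only on $V$, with the following property. For every $0<\rho<\rho_0$ there is a $c_s(\rho)>0$ such that, whenever $L\to\infty$ and $N/L^3\to\rho$,
\[
L\big(E^{(d)}_{N,L}-E_{N,L}\big)\longrightarrow c_s(\rho)\,\lambda^{(d)}\qquad\text{for all }d\in\mathbb N .
\]
\end{thm}

Thus the gap is $2\pi c_sL^{-1}(1+o(1))$. The density stays fixed, and no error term depending on $\rho\mathfrak a^3$ remains. The second theorem shows that the dispersion relation is linear. Let $E^{(d)}_{N,L}(k)$ be the eigenvalues in the sector $P=k/L$, and let $\lambda^{(d)}(k)$ list the energies of the phonon configurations with momentum $k$.

\begin{thm}\label{Th:Momentum}
In the same limit, $L\big(E^{(d)}_{N,L}(k)-E_{N,L}\big)\to c_s(\rho)\lambda^{(d)}(k)$ for all $k\in2\pi\Z^3$ and $d\in\mathbb N$. In particular, the lowest excitation energy at momentum $k/L\ne0$ is $c_s|k/L|(1+o(1))$.
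\end{thm}

We make no claim about momenta that stay fixed as $L\to\infty$, which are also covered by the conjectures in \cite{CDZ}. The last theorem identifies $c_s$.

\begin{thm}\label{Th:Sound}
The function $e$ is twice continuously differentiable on $(0,\rho_0)$, and
\[
c_s(\rho)^2=2\rho\,e''(\rho),\qquad\lim_{\rho\to0}e''(\rho)=8\pi\mathfrak a .
\]
Moreover, $E_{N,L}=L^3e(N/L^3)+O(L^{-1})$ in the limit of Theorem \ref{Th:Spectrum}.
\end{thm}

We compute the canonical partition function at inverse temperature $\beta\sim L$ up to a factor $1+o(1)$ and invert the Laplace transform. Sections \ref{Sec:Two} and \ref{Sec:Many} rewrite the Feynman-Kac formula \cite{G} exactly as a lattice field theory with a large parameter. This combines the splitting of Markov kernels \cite{N} with a signed, but bounded, correction for the interaction. Sections \ref{Sec:Gauss} and \ref{Sec:Large} express all deviations from a complex Gaussian, including large fields and vortices, as a gas of exponential sources. Section \ref{Sec:RG} controls this gas by a renormalization group.

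The use of density and phase variables goes back to Popov \cite{P}. The renormalization group follows the treatment of dipole gases and gradient models in \cite{GK,BY,AKM}, with a polynomial finite range decomposition in the spirit of \cite{Ba}. We place the norms on the sources instead of the fields, which removes the need for large field regulators.

\section{The two-body Problem}\label{Sec:Two}
Fix a small $\delta>0$, and let $\rho$ be small depending on $\delta$. Put
\[
\tau:=\delta/\rho,\qquad M:=\rho\tau^{3/2}=\delta\sqrt\tau,\qquad R:=(\log M)^2,
\]
and let $\Lambda$ be the smallest power of $3$ above $e^{\sqrt{\log M}}$. All estimates are uniform in two further parameters, a length $\ell\in[\sqrt\tau,2\sqrt\tau]$ and a density $\tilde\rho\in[\rho/2,2\rho]$. We set $\nu:=\tilde\rho\ell^3$. Constants $c,C$ depend only on $V$, constants $c_\delta,C_\delta$ also on $\delta$, and $A\lesssim B$ means $A\le C_\delta R^CB$. Until Section \ref{Sec:RG}, $o(1)$ refers to $\rho\to0$ at fixed $\delta$. Note that $R^C\ll\Lambda\ll M^{1/C}$.

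Unless they are called physical, lengths and times are measured in units of $\ell$ and $\tau$. The unit cubes centred at the sites of $\Z^4$ are \emph{cells}, and the cells at one time form a \emph{slab}. A \emph{step} $b$ is a path across one slab. Let $\mathsf p$ be the Wiener measure on steps, with physical generator $\Delta$ and Lebesgue distributed starting point. For steps in the same slab put $\pi(b,b'):=1-\exp(-\int V(b-b'))$, with the integral taken in physical units, and otherwise put $\pi:=0$. Let $n_r(b)$ be the maximal number of non-overlapping time intervals over which $b$ moves a physical distance at least $r$. The \emph{size} of $b$ is $|b|:=1+n_\ell(b)+n_1(b)/\tau$. Finally, in physical units and for a Brownian motion $B$ with generator $2\Delta$, let
\[
I(t):=\int_{\R^3}\E\Big[1-e^{-\int_0^tV(x+B_{t'})\dd t'}\Big]\dd x .
\]

\begin{lem}\label{Lem:Two}
For small $c$, the weight $e^{c|b|}$ has bounded expectation, the kernel of $e^{c|b|}\mathsf p$ in the two endpoints is bounded, and
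\begin{equation}\label{Eq:Collision}
\int\mathsf p(\dd b')\,e^{c|b'|}\pi(b,b')\le C\delta M^{-1}|b| .
\end{equation}
Furthermore $I(t)/t\to8\pi\mathfrak a$ as $t\to\infty$, and two independent steps started uniformly in the same cell satisfy $\E\,\pi\ge c\delta/M$.
\end{lem}
\begin{proof}
Each interval counted by $n_r$ contains one of the successive exit times from balls of radius $r/2$. These times have independent increments, which gives the exponential moment uniformly in $\tau$. For the kernel, bound $e^{c|b|}$ by the sum of the squared weights of the two halves of $b$, up to a constant, and use the bounded heat kernel on the other half. If $\pi(b,b')\neq0$, the starting point of $b'$ lies in a sausage of physical volume at most $C(1+n_1(b)+n_1(b'))$. Since $\tau/\ell^3\asymp\delta/M$, Eq.~\eqref{Eq:Collision} follows.

The function $I$ is subadditive, so $I(t)/t$ converges. By the Feynman-Kac formula, and monotone convergence if $V$ is unbounded,
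\[
\alpha^2\int_0^\infty e^{-\alpha t}I(t)\dd t=\min_w\int\big(2|\nabla w|^2+V(1-w)^2+\alpha w^2\big).
\]
Letting $\alpha\to0$ identifies the limit, as in \cite{KL}. By Cauchy-Schwarz and the sausage bound, the region $|x|>\ell/2$ contributes at most $C\varepsilon\tau e^{-c/\varepsilon}$ to $I(\varepsilon\tau)$. A small fixed $\varepsilon$ therefore gives the last claim.
\end{proof}

\section{The many-body Problem as a Lattice Field Theory}\label{Sec:Many}
Let $T:=L/\ell$ and $T_0:=\beta/\tau$ be large integers, and let $y\in\ell\Z^3$. Let $\Gamma\subset\Z^4$ be generated by $Te_1,Te_2,Te_3$ and $T_0e_0+y/\ell$, where $e_0$ is the time direction, and put $\T:=\Z^4/\Gamma$. Consider the gas of Brownian loops on $\R^4/\Gamma$ with the weight $\prod_{\{b,b'\}}(1-\pi(b,b'))$. Let $Z(N,D)$ be the contribution of the configurations with $N$ steps per slab and total physical displacement $D\in Ny+L\Z^3$. The Feynman-Kac formula \cite{G} reads
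\[
\operatorname{Tr}\Big[e^{iP\cdot y}e^{-\beta(H_{N,L}-2A\cdot P+N|A|^2)}\Big]=\sum_De^{iA\cdot D}Z(N,D),\qquad A\in\R^3 .
\]
Galilean boosts shift $P$ by $\frac{2\pi N}L\Z^3$ and commute with $H_{N,L}-P^2/N$. Let $(\mathsf E_j,\mathsf P_j)$ be the joint eigenvalues of $(H_{N,L}-P^2/N,P)$ with $\mathsf P_j\in\frac NL[-\pi,\pi)^3$, ordered by $\mathsf E_j$. In the Fourier inversion, the sum over boosts extends the $A$-integral to $\R^3$, so
\begin{equation}\label{Eq:Trace}
Z(N,D)=\Big(\frac{L^2}{4\pi\beta N}\Big)^{3/2}e^{-\frac{|D|^2}{4\beta N}}\sum_je^{-\beta\mathsf E_j+i\mathsf P_j\cdot(y-D/N)} .
\end{equation}

\subsection{Cutting the Loops}
The heat kernel across a slab exceeds an absolute constant $10s>0$ when both points lie in the same cell. We can therefore mark steps at random, so that the marked steps are Brownian bridges whose endpoints lie in a common cell and have density $10s$. Join any two steps independently with probability $\pi(b,b')$. The interaction weight is the probability that the resulting graph has no edge. For a graph $G$ with set of marked vertices $G_1$, define
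\[
\omega(G):=\Big(\frac{10}9\Big)^{|G_1|}\sum_{S\subset G_1}\Big(-\frac1{10}\Big)^{|S|}\mathbf 1(G\setminus S\text{ has no edge}).
\]
This function is multiplicative over connected components and equals $1$ on a single vertex. Binomial inversion gives
\begin{equation}\label{Eq:Inversion}
\mathbf 1(G\text{ has no edge})=\sum_{S\subset G_1}\Big(\frac1{10}\Big)^{|S|}\Big(\frac9{10}\Big)^{|G_1\setminus S|}\omega(G\setminus S).
\end{equation}

\begin{lem}\label{Lem:Omega}
We have $|\omega(G)|\le2^{-\operatorname{mat}(G)}$, where $\operatorname{mat}(G)$ is the maximal number of disjoint edges.
\end{lem}
\begin{proof}
Let $v$ be a vertex of degree $k\ge1$, and let $G'$ be $G$ without $v$ and its neighbours. A contributing set $S$ contains either $v$ or all its neighbours, so $|\omega(G)|\le\frac19|\omega(G\setminus v)|+\frac{10}9\,9^{-k}|\omega(G')|$. The matching numbers drop by at most $1$ and $k$, respectively. The claim follows by induction, since $\frac29+\frac{10}9(\frac29)^k<1$.
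\end{proof}

The steps in $S$ in Eq.~\eqref{Eq:Inversion} no longer interact. Their bridges integrate to one and leave the rank one kernel $s\mathbf 1\otimes\mathbf 1$ in each cell. We cut the loops at these steps. The other steps have the measure $\mathsf p'$, obtained from $\mathsf p$ by weighting marked steps with $\frac9{10}$. Its kernel has row and column integrals $1-s$.

An \emph{excursion} $\gamma$ from the site $x$ starts at a uniform point of the top face of the cell $x$ and makes $k\ge0$ steps according to $\mathsf p'$. It ends, with weight $s$, at the site $x'$ whose cell it enters next. This defines a measure $\lambda$ on excursions, with mass one leaving and mass one entering each site. The duration $t(\gamma):=k+1$ has mean $1/s$. We let $\lambda$ include the measure of the uncut loops, and call both kinds of objects \emph{paths}. Put $|\gamma|:=1+\sum_{b\in\gamma}|b|$. For small $c$ the kernel of $e^{c|b|}\mathsf p'$ has row and column integrals at most $1-s/2$. Summing geometric series before and after a distinguished step, Lemma \ref{Lem:Two} gives
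\begin{equation}\label{Eq:Paths}
\int_{\gamma\text{ from }x}\lambda(\dd\gamma)e^{c|\gamma|}\le C,\qquad\int\lambda(\dd\gamma)e^{c|\gamma|}\sum_{b'\in\gamma}\pi(b,b')\le C\delta M^{-1}|b| .
\end{equation}
For loops, ``from $x$'' means visiting the cell $x$, and one uses the boundedness of the kernel.

Let $u_x\ge0$ be a field on the sites. Let $\eta(x,e)$, $e\in\{e_0,\pm e_1,\pm e_2,\pm e_3\}$, be a field on directed edges. We call $\eta$ a $1$-form if it is odd under the reversal of spatial edges. Attach to each path a lattice path with the same displacement, which runs first in time and then along the spatial axes in uniformly random order. Let $\eta(\gamma)$ be the sum of $\eta$ along it. Define
\[
\Xi(u,\eta):=\sum_{k\ge0}\frac1{k!}\int\E\,\omega(\gamma_1,\dots,\gamma_k)\prod_{i=1}^kMu_{x_i}u_{x_i'}e^{\mu t(\gamma_i)+i\eta(\gamma_i)}\lambda(\dd\gamma_i),
\]
where $\omega$ is evaluated on the random graph of all steps, and $Mu_xu_{x'}$ is replaced by $1$ for loops. For small $|\mu|$ we have
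\begin{equation}\label{Eq:Field}
e^{\mu T_0N}Z(N,D)=\int\prod_{x\in\T}2Mu_xe^{-Mu_x^2}\dd u_x\int\dd\eta\;\Xi(u,\eta)\,e^{-i(NT_0,\,D/\ell)\cdot A}.
\end{equation}
Here $\dd\eta$ is the normalized Haar measure on the forms $\eta=\nabla\theta+A$ modulo $2\pi$, with $A\in\R^4$ constant. Indeed, the $\eta$-integral fixes $N$ and $D$, and forces equal numbers $n_x$ of excursions to enter and to leave $x$. The $u_x$-integral then produces $n_x!$, which is the number of ways to glue them.

\subsection{The Mayer Series}
Define $\omega^T$ by $\omega=\sum\prod\omega^T$, where the sum runs over the partitions of $\{\gamma_1,\dots,\gamma_k\}$. Contract each path to one vertex. Then
\begin{equation}\label{Eq:Tree}
|\omega^T(\gamma_1,\dots,\gamma_k)|\le2^{k-1}\,\#\{\text{spanning trees of the contracted graph}\}.
\end{equation}
We recall the argument from \cite[Ch.~9]{FMN}. By multiplicativity, $\omega^T$ is a sum over partitions into connected blocks. Each term is $\prod\omega(\text{block})$ times the Ursell function of the quotient graph, which is bounded by its number of spanning trees. Together with a tree in each block, such a tree yields a spanning tree with a distinguished subset of edges, and this map is injective.

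Expectation commutes with truncation, because the edges are independent. For a tuple $\bg=(\gamma_1,\dots,\gamma_k)$, extend $t$, $\eta$ and the size additively, and put $w(\dd\bg):=M^{k-1}e^{\mu t(\bg)}\E\,\omega^T\lambda^{\otimes k}(\dd\bg)/k!$. Let $\int_x$ denote integration over the tuples whose first path starts at $x$. We integrate the trees from the leaves, using Eq.~\eqref{Eq:Paths}, the bound $|\gamma|^n\le n!c^{-n}e^{c|\gamma|}$ and Cayley's formula. This shows that the tuples of $k$ paths satisfy
\begin{equation}\label{Eq:Mayer}
\int_x|w|(\dd\bg)\,e^{c|\bg|}\le C(C\delta)^{k-1}.
\end{equation}
Hence, as long as $u\le2u_*$ with $u_*:=\delta^{-1/4}$,
\[
\log\Xi(u,\eta)=M\int w(\dd\bg)\,u^\bg e^{i\eta(\bg)},\qquad u^\bg:=\prod_iu_{x_i}u_{x_i'} .
\]
Call $\bg$ \emph{short} if $|\bg|\le R$, and \emph{long} otherwise. Short tuples contain no loops and do not feel the torus. Set
\[
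F(\varrho,\mu):=-\varrho+\int_{0,\,\mathrm{short}}w(\dd\bg)\varrho^k=:-\varrho+\sum_{k\ge1}F_k(\mu)\varrho^k .
\]
Then $F_1(0)=1+o(1)$ and $F_1'(0)=s^{-1}+o(1)$.

\begin{lem}\label{Lem:Virial}
We have $-2F_2(0)=8\pi\mathfrak a\,M\tau s^{-2}\ell^{-3}(1+o(1))$, which is of order $\delta$.
\end{lem}
\begin{proof}
For two excursions, $\E\,\omega=\prod_t(1-\vartheta_t\vartheta'_t\pi_t)$. Here $t$ runs over the common slabs, and $\vartheta$ is $\frac{10}9$ for marked steps and $1$ otherwise. The steps of all excursions have intensity $s^{-1}\mathsf p'$, and $\vartheta\mathsf p'=\mathsf p$. The terms linear in $\pi$ therefore contribute $Ms^{-2}\ell^{-3}I(\tau)$. All factors have modulus at most one, so the rest is bounded by $C\sum_{t<t'}\pi_t\pi_{t'}$. Comparing with free Brownian paths, the terms with $t'-t=n$ contribute at most $CM\ell^{-3}\big((n+1)I(\tau)-I((n+1)\tau)\big)=o(1)$. They are also bounded by $C\delta e^{-cn}$, by Eq.~\eqref{Eq:Paths}. Long pairs contribute $O(e^{-cR})$.
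\end{proof}

\subsection{Positivity of the Action}
Given real $h_r,h_t$ of size at most $M^{-1/4}$, choose $(\bar\varrho,\mu)$ such that
\[
2\sqrt{M\bar\varrho}\;\partial_\varrho F=h_r,\qquad\sqrt M\,(\partial_\mu F-\nu/M)=h_t .
\]
On bounded sets, $F=\varrho(F_1(\mu)-1)+O(\delta)$ together with its derivatives. The implicit function theorem thus provides a solution $\mu=O(\delta)$, $\bar\varrho=s\nu/M+O(\delta)$, which is continuous in $(h_r,h_t)$. Put $\bar u:=\sqrt{\bar\varrho}$ and introduce the variables
\[
r_x:=\sqrt M(u_x-\bar u),\qquad\xi_x:=\big(r_x,\sqrt M\eta(x,\cdot)\big)\in\R^8,\qquad\xi^0_x:=\sqrt M\eta(x,e_0).
\]
By \emph{symmetric} we mean invariant under the spatial cubic group, and under $\eta\mapsto-\eta$ combined with complex conjugation. Finally let
\[
J_x:=\frac12\int_{x,\,\mathrm{short}}\lambda(\dd\gamma)\big(u_x^2+u_{x'}^2-2u_xu_{x'}\cos\eta(\gamma)\big).
\]

\begin{lem}\label{Lem:Action}
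There are $\epsilon_\delta>0$ and translates $S_x$ of a symmetric entire function of $\xi$, of range $CR$, such that for all $1$-forms $\eta$
\begin{multline}\label{Eq:Action}
M\sum_xu_x^2-M\int_{\mathrm{short}}w(\dd\bg)u^\bg e^{i\eta(\bg)}+i\nu\sum_x\eta(x,e_0)\\
=\sum_x\Big(S_x+\frac{\epsilon_\delta}2|\xi_x|^2-h_rr_x-ih_t\xi_x^0-MF(\bar\varrho,\mu)\Big).
\end{multline}
The function $S_x$ vanishes to second order at $\xi=0$, and its Hessian $q_x$ there decays exponentially away from $x$, uniformly in $M$. For arbitrary real fields with $0\le u\le u_*$ and $|\eta|\le5$,
\begin{equation}\label{Eq:Positive}
\Re S_x\ge(1-C\sqrt\delta)MJ_x\ge0 .
\end{equation}
At such fields the derivatives of order $n=2,3$ are $\lesssim M^{1-n/2}$. This remains true in norm if the $\xi$ are shifted by elements of norm at most $M^{1/4}$ of a commutative Banach algebra.
\end{lem}
\begin{proof}
Let $u_1,\dots,u_{2k}$ be the values of $u$ at the endpoints of $\bg$, and define
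\begin{align*}
Y(\bg)&:=\frac1{2k}\sum_iu_i^{2k}-u^\bg e^{i\eta(\bg)}+i\bar\varrho^k\eta(\bg),\\
\mathcal V_x&:=F(\bar\varrho,\mu)+\partial_\varrho F(\bar\varrho,\mu)(u_x^2-\bar\varrho)-F(u_x^2,\mu).
\end{align*}
Both vanish to second order. By translation invariance, Eq.~\eqref{Eq:Action} holds with
\[
\tilde S_x:=M\int_{x,\,\mathrm{short}}w(\dd\bg)Y(\bg)+M\mathcal V_x-\partial_\varrho F(\bar\varrho,\mu)\,r_x^2-\frac{\epsilon_\delta}2|\xi_x|^2
\]
in place of $S_x$. The terms linear in the spatial components of $\eta$ cancel by symmetry.

Lemma \ref{Lem:Virial} and Eq.~\eqref{Eq:Mayer} give $\mathcal V_x\ge c\delta(u_x^2-\bar\varrho)^2$ for $u_x\le u_*$. The displacements $e_0$, $2e_0$ and $2e_0\pm e_i$ have $\lambda$-probability at least $c$. By the triangle inequality, every directed edge therefore satisfies $|u_x-u_{x+e}e^{i\eta(x,e)}|^2\le C(J_x+J_{x-2e_0})$. In particular
\[
|\xi_x|^2\le C_\delta M\sum_{|x''-x|\le2}(J_{x''}+\mathcal V_{x''}).
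\]
Taylor's formula bounds $\frac1{2k}\sum u_i^{2k}-u^\bg$ by $Ck^2u_*^{2k-2}\max|u_i-u_{i'}|^2$, and we have $1-\cos\eta(\bg)\le k\sum_i(1-\cos\eta(\gamma_i))$. Using the triangle inequality along lattice paths, we obtain
\[
|\Re Y(\bg)|\le C|\bg|^Cu_*^{2k-2}\sum_{|x''-x|\le C|\bg|}J_{x''}.
\]
The part $\lambda$ of $w$ contributes exactly $MJ_x$ to $\Re\tilde S_x$. By Eq.~\eqref{Eq:Mayer} and $\mu=O(\delta)$, the rest satisfies $\int_{x,\,\mathrm{short}}|w-\lambda|e^{c|\bg|}u_*^{2k-2}\le C\sqrt\delta$. Hence, for small $\epsilon_\delta$ and suitable $c,C$,
\[
S_x:=\tilde S_x+C\sqrt\delta\,M\sum_{|x''-x|\le CR}e^{-c|x''-x|}\big(J_{x''}+\mathcal V_{x''}-J_x-\mathcal V_x\big)
\]
satisfies Eq.~\eqref{Eq:Positive}, and $\sum S_x=\sum\tilde S_x$. The bounds on derivatives follow term by term from Eq.~\eqref{Eq:Mayer}.
\end{proof}

\section{The Gaussian and its Sources}\label{Sec:Gauss}
Let $\nabla^\alpha$ denote a product of $|\alpha|$ lattice derivatives in the directions $\pm e_0,\dots,\pm e_3$. Let $\mathcal H$ be the finite dimensional real space of symmetric coefficient arrays of polynomials
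\[
h(x,\xi)=h^{(0)}+\sum_{|\alpha|\le2}h^{(1)}_\alpha\cdot\nabla^\alpha\xi_x+\tfrac12\,\xi_x\cdot h^{(2)}\xi_x ,
\]
with the norms $|h|_j:=\Lambda^{4j-5}|h^{(0)}|+\sum_\alpha\Lambda^{j(2-|\alpha|)}|h^{(1)}_\alpha|+|h^{(2)}|$. We fix a \emph{counterterm} $h_1\in\mathcal H$ with $|h_1|_1\le M^{-3/10}$, to be determined in Section \ref{Sec:RG}. For $1$-forms, the linear part of $\sum_xh_1(x,\xi)$ equals $\sum_x(h_rr_x+ih_t\xi^0_x)$ with real $h_r,h_t$. These are the values we use in Lemma \ref{Lem:Action}.

We write $(\cdot,\cdot)$ for the bilinear pairing of fields and set
\[
Q:=\sum_xq_x+\epsilon_\delta+h_1^{(2)},\qquad\text{so that}\qquad\frac{\epsilon_\delta}2+\sum_x\Re q_x\le\Re Q\le C_\delta .
\]
Here $\Re q_x\ge0$ by Eq.~\eqref{Eq:Positive}. Fix a polynomial $\mathcal R$ in $\Re Q$, with coefficients depending only on $\delta$, such that $0\le\mathcal R-(\Re Q)^{-1}\le\epsilon_\delta/(8C_\delta^2)$.

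Let $W$ be the space of all $\xi$ with $\eta=\nabla\theta+A$. We equip it with $\prod\dd r_x$ times the lift of the Haar measure. Let $Z_G:=\int_We^{-(\xi,Q\xi)/2}$, and let $\mathcal C$ be the covariance of this complex Gaussian. Let $\mathcal D(k)$ be the determinant of the $2\times2$ symbol of $Q$ in the variables $(r,\sqrt M\theta)$. By symmetry the diagonal kernels are real and the off-diagonal kernel is imaginary. Thus $\mathcal D$ is a real, even trigonometric polynomial with $c_\delta|k|^2\le\mathcal D(k)\le C'_\delta$ on $[-\pi,\pi]^4$. By Cramer's rule, $\mathcal D\mathcal C$ is a trigonometric polynomial of degree $CR$ which vanishes to second order at $k=0$.

We decompose into scales with Fej\'er polynomials. Write $\mathcal D/C'_\delta=\sin^2\vartheta$, and put $\kappa_i:=\lfloor\Lambda^i/R^2\rfloor$ and
\[
\phi_j:=\prod_{i=2}^j\Big(\frac{\sin\kappa_i\vartheta}{\kappa_i\sin\vartheta}\Big)^{12},\qquad f_j:=1-(1-\phi_j)^2 .
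\]
Then $1=f_1\ge f_2\ge\dots\ge0$ are polynomials in $\mathcal D$, of range $C\Lambda^j/R$, and $1-f_j$ is divisible by $\mathcal D^2$. For $j\ge2$ we have $f_j\le C_\delta(1+\kappa_j|k|)^{-12}$.

\subsection{Sources}
A \emph{source} $l=(z,m)$ consists of two finitely supported objects. The first is a family $(z_\alpha)_{|\alpha|\le3}$ of $\mathbb C^8$-valued fields, acting by $(z,\xi):=\sum_\alpha(z_\alpha,\nabla^\alpha\xi)$. The second is a closed lattice $2$-form $m$ with values in $2\pi\sqrt M\Z$, the vorticity. We write $z$ for $(z,0)$, and
\[
|l|_j:=\sum_\alpha\Lambda^{-j(2+|\alpha|)}\|z_\alpha\|_{\ell^1}+\Lambda^{-j}\|m\|_{\ell^1}.
\]
Suppose $j\ge2$ and $T,T_0\ge\Lambda^j$. For any Fourier multiplier $O$ bounded by $C_\delta$, the decay of $f_j$ gives
\begin{equation}\label{Eq:Smooth}
|(z,f_jOz')|\lesssim|z|_j|z'|_j .
\end{equation}
Choose a real $1$-form $n$ on $\T$ such that $\dd n-m$ is constant, and regard it as a field $\xi$ with $r=0$. For a real even multiplier $f$ define
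\[
\mathcal E_f(z,m):=\tfrac12\big(z-Qn,f\mathcal C(z-Qn)\big)+(z,fn)-\tfrac12(n,fQn).
\]
This does not depend on the choice of $n$, and $Z_Ge^{\mathcal E_1(z,m)}=\int_{n+W}e^{-(\xi,Q\xi)/2+(z,\xi)}$. Directly from the definition,
\begin{equation}\label{Eq:Convert}
\mathcal E_f(z,m+\dd n')=\mathcal E_f(z-Qn',m)+(z,fn')-\tfrac12(n',fQn').
\end{equation}

\begin{lem}\label{Lem:Stable}
If $f\ge0$, then $\Re\mathcal E_f(z,m)\le\frac12(\Re z,f\mathcal R\Re z)$. Moreover, $\mathcal E_{f_j-f_{j+1}}$ is a quadratic form in $(z,m)$ of range less than $\Lambda^{j+1}/10$, which is locally independent of the torus.
\end{lem}
\begin{proof}
Let $\Psi(\xi):=-\frac12(\xi,Q\xi)+(z,\xi)$. Then $\mathcal E_1$ is the value of $\Psi$ at its critical point $\xi'+i\xi''$, where $\xi'\in n+W$ and $\xi''\in W$. Thus $\mathcal E_1=\Psi(\xi')-\frac12(\xi'',Q\xi'')$, and
\[
\Re\mathcal E_1\le\Re\Psi(\xi')\le\tfrac12(\Re z,(\Re Q)^{-1}\Re z).
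\]
Applying this to $\sqrt fz$ and $\sqrt fn$ gives the first claim.

If $f=\mathcal D^2p$ with $p$ a polynomial in $\mathcal D$, then
\[
\mathcal E_f=\tfrac12(z,p\mathcal D^2\mathcal Cz)+(z,p\mathcal Dv)-\tfrac12(v,pQv),\qquad v:=\mathcal D(1-\mathcal CQ)n .
\]
The operator $\mathcal D(1-\mathcal CQ)$ has range $CR$ and annihilates gradients. It also annihilates affine fields, since its symbol vanishes to second order. A closed form in a box is a gradient, so $v(x)$ is a linear function of the values of $m$ within distance $CR$ of $x$.
\end{proof}

The imaginary part of $z$ and the vorticity do not appear in this upper bound. For this reason polynomial weights will suffice for them.

Let $\mathbf p$ be a constant field with $(\mathbf p,\xi)=(NT_0,D/\ell)\cdot A$ on $W$. Let $(\mathbf p_0,\xi):=\nu\sum_x\eta(x,e_0)$ and $z_0:=-i(\mathbf p-\mathbf p_0)$. If $m=\dd n$ with $n$ valued in $2\pi\sqrt M\Z$, define
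\[
\mathcal T_j(z,m):=e^{i(\mathbf p,n)}\exp\mathcal E_{f_j}(z+z_0,m),
\]
and put $\mathcal T_j:=0$ if $m$ is not exact. The phase is well defined because $(NT_0,D/\ell)\in\Gamma$. Since $z_0$ is constant and $f_j(0)=1$, we have $\mathcal T_j=\exp(\mathcal E_{f_j-f_{j+1}})\,\mathcal T_{j+1}$. For the same reason, Eq.~\eqref{Eq:Convert} gives
\begin{equation}\label{Eq:Vortex}
\mathcal T_j(z,m+\dd n)=\mathcal T_j(z-Qn,m)\exp\Big((z,f_jn)-\tfrac12(n,f_jQn)+i(\mathbf p_0,n)\Big)
\end{equation}
for every $n$ valued in $2\pi\sqrt M\Z$.

\subsection{Polymers}
From now on we assume $\Gamma\subset\Lambda^{j_*}\Z^4$ and $T,T_0\ge10\Lambda^{j_*}$. For $j\le j_*$, the \emph{$j$-blocks} are the cubes of side $\Lambda^j$ centred at $\Lambda^j\Z^4$. A \emph{polymer} $X$ is a connected union of $|X|$ blocks, where touching at a corner counts. Polymers are \emph{compatible} if they do not touch. An \emph{activity} $K$ assigns to each $X$ a complex measure $K(X)$ on the sources supported within distance $\Lambda^j/10$ of $X$. We define
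\begin{align*}
\mathcal Z_j(K)&:=\sum_{\{X_i\}\text{ compatible}}\int\mathcal T_j\Big(\sum_il_i\Big)\prod_iK(X_i)(\dd l_i),\\
w_j(l)&:=(1+|l|_j)^{10}\exp\Big(\tfrac12(\Re z,f_j\mathcal R\Re z)\Big),\\
\|K\|_j&:=\sup_B\sum_{X\supset B}\Lambda^{|X|}\int w_j\,\dd|K(X)| ,
\end{align*}
where $B$ runs over the $j$-blocks. We call $\int w_j\,\dd|\cdot|$ the \emph{$j$-norm} of a measure. By the finite range of $f_j\mathcal R$, the weight $w_j$ is submultiplicative over compatible polymers. Activities and their norms also make sense on $\Z^4$.

A measure on sources $z$ \emph{represents} the function $\xi\mapsto\int e^{(z,\xi)}$. Two compactly supported measures representing the same function have the same moments. They are therefore interchangeable in $\mathcal Z_j$, because $\mathcal T_j$ is entire in $z$. For $j=1$ this holds for all measures of finite norm, since $\mathcal T_1$ is a Gaussian integral. By Cauchy's formula, $\zeta=(z,\xi)$ satisfies
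\begin{equation}\label{Eq:Cauchy}
\zeta=\oint\frac{e^{t\zeta}\,\dd t}{2\pi it^2},\qquad e^\zeta-1-\zeta-\frac{\zeta^2}2=\oint\frac{e^{t\zeta}\,\dd t}{2\pi it^3(t-1)} .
\end{equation}
If $j\ge2$ and $|z|_j\le\varepsilon$, we take the radius $R^{-C}/\varepsilon$, so that $w_j(tz)\le C$ by Eq.~\eqref{Eq:Smooth}. This represents $\zeta$ with $j$-norm $\lesssim\varepsilon$, a product $\zeta\zeta'$ with $j$-norm $\lesssim\varepsilon\varepsilon'$, and, if $\varepsilon\le\Lambda^{-1}$, the Taylor remainder with $j$-norm $\lesssim\varepsilon^3$. For $j=1$ the first two bounds hold with an extra factor $\Lambda^C$. We identify $h\in\mathcal H$ with the activity on single blocks $B$ that represents $\sum_{x\in B}h(x,\xi)$ in this way. Then $\|h\|_j\le\Lambda^C|h|_j$.

\section{Control of the Large Fields}\label{Sec:Large}
\begin{prop}\label{Prop:Start}
There are an activity $K_1$ with $\|K_1\|_1\le M^{-1/3}$ and a real number $\mathfrak c$, independent of the torus, such that for all $N$ and $D$
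\[
e^{\mu T_0N}Z(N,D)=e^{\mathfrak c|\T|}\,Z_G\,\mathcal Z_1(h_1+K_1).
\]
The construction of $K_1$ is local. On $\Z^4$ it is symmetric and invariant under block translations.
\end{prop}
\begin{proof}
\emph{Step 1: Decomposition.} Let $\chi_0\ge0$ be smooth, even and supported in $[-4,4]$, with $\sum_k\chi_0(t+2\pi k)^2=1$. Insert $\chi_0(\eta)^2$ for every temporal edge and $\chi_0(\eta)$ for every directed spatial edge. This turns the integral in Eq.~\eqref{Eq:Field} into a sum over exact $m=\dd n$ of integrals over $n+W$, restricted to $u\ge0$.

Put $t_M:=M^{1/100}$. Let $\chi_x$ be a product of smooth even cutoffs of scale $t_M$, equal to $1$ for $|\xi_x|_\infty\le t_M$ and to $0$ for $|\xi_x|_\infty\ge2t_M$. Insert $1=\chi_x+(1-\chi_x)$, and let $\Omega$ be the set of sites where the second term is chosen. Then $m$ lives on plaquettes touching $\Omega$, and $|m|\le C\sqrt M$. Outside $\Omega$ we can drop $\chi_0$ and the condition $u\ge0$.

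Tile the lattice by cubes of side $R_b$, one of them centred at $0$. Here $R_b$ is a large power of $3$, fixed in Appendix \ref{App:Dense}. Let $\Omega_b$ be the union of the cubes containing a site with $u_x>u_*$. Let $\tilde u$ vanish on $\Omega_b$ and equal $u$ elsewhere, and put
\[
\Theta:=e^{-M\sum_{x\in\Omega_b}u_x^2}\;\Xi(u,\eta)/\Xi(\tilde u,\eta).
\]
We apply Lemma \ref{Lem:Action} to $(\tilde u,\eta)$. Apart from $e^{\mathfrak c|\T|+(z_0,\xi)+i(\mathbf p,n)}$, the integrand is the product of the cutoffs, the Jacobians $u_x/\bar u$, the factor $\Theta$, the exponential of the long part of $\log\Xi(\tilde u,\eta)$, and
\begin{equation}\label{Eq:Integrand}
e^{-(\xi,Q\xi)/2}\prod_x\exp\Big(h_1(x,\xi)-S_x(\xi)+\tfrac12(\xi,q_x\xi)\Big),
\end{equation}
where $\xi$ refers to $(\tilde u,\eta)$.

Let $\Omega'\subset\Omega''$ be neighbourhoods of $\Omega$ with radii of order $R$, chosen as follows. The factors with $x\notin\Omega'$ do not involve $\Omega\cup\Omega_b$, and those with $x\in\Omega'$ involve only $\Omega''$. Let $\psi$ be smooth, odd and compactly supported, with $\psi(t)=t$ on $[-2,2]$. Replace $\xi$ componentwise by $t_M\psi(\xi/t_M)$ in the factors and Jacobians with $x\notin\Omega'$. Do the same in the amplitudes $u_x$, $x\notin\Omega''$, that occur in $\Theta$ and in the long tuples. This changes nothing on the support of the cutoffs. Only now write $\chi_x=1+(\chi_x-1)$ for $x\notin\Omega''$, and let $\Omega_0$ be the set where the second term is chosen.

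Let $\mathfrak b$ be an even smooth probability density on $[-1,1]$. For each component $\xi_i$ on $\Omega''\cup\Omega_0$ insert $1=\int\mathfrak b(\xi_i-\bar\xi_i)\dd\bar\xi_i$, with one exception. On $\Omega\cup\Omega_b$ we regard $u_x$ as a parameter and put $\bar r_x:=\sqrt M(\tilde u_x-\bar u)$. There we supply a new variable $r_x$ by inserting $1=\int\mathfrak b(r_x-\bar r_x)\dd r_x$. We evaluate the Gaussian in Eq.~\eqref{Eq:Integrand} at the new variables and compensate in the factors with $x\in\Omega'$. This is possible because the quadratic forms in Eq.~\eqref{Eq:Integrand} add up to $-\frac{\epsilon_\delta}2\sum|\xi_x|^2$. Now $\xi$ ranges over all of $n+W$.

\emph{Step 2: Bounds.} Let $\mathfrak A$ be the Banach algebra of the functions $\int e^{i(p,\xi)}\mathfrak m(\dd p)$, with the norm $\int(1+\|p\|_{\ell^1})^{10}\dd|\mathfrak m|$. Its elements are superpositions of imaginary sources. We have $\|t_M\psi(\xi_i/t_M)\|\le Ct_M$ and $\|e^{i\eta(\gamma)}\|\le e^{\delta|\gamma|}$. On the support of $\mathfrak b$ we may replace $\xi_i$ by $\bar\xi_i+\psi(\xi_i-\bar\xi_i)$, which is a constant up to an element of bounded norm. We expand the exponentials with $x\notin\Omega'$, and that of the long tuples, into power series. This produces three kinds of \emph{pieces}:
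\begin{itemize}
\item[(a)] counterterms $h_1(x,\cdot)$, of norm $\lesssim M^{-1/4}t_M^2$;
\item[(b)] terms $-S_x+\frac12(\xi,q_x\xi)+\log(u_x/\bar u)$, of norm $\lesssim M^{-1/2}t_M^3$ by Lemma \ref{Lem:Action};
\item[(c)] long tuples, whose norms, weighted by $e^{\delta|\bg|}$, sum to at most $C_\delta Me^{-cR}$ per site.
\end{itemize}
The sites of $\Omega\cup\Omega_0$ are pieces of a fourth kind. To bound them, put
\[
\mathfrak q:=\sum_{x\in\Omega'}\Re q_x+\frac{\epsilon_\delta}2\mathbf 1_{\Omega''\cup\Omega_0},\qquad a:=\mathfrak q\bar\xi .
\]
Since $0\le\mathfrak q\le\Re Q$, we have $(a,\mathcal Ra)\le(\bar\xi,\mathfrak q\bar\xi)+\frac{\epsilon_\delta}8|\bar\xi|^2$. We write the product of the exponentials with $x\in\Omega'$ as $e^{(a,\xi)}$ times an element of $\mathfrak A$. By Lemma \ref{Lem:Action}, the logarithm of this element equals
\[
-(\bar\xi,\mathfrak q\bar\xi)+\sum_{x\in\Omega'}\Big(\tfrac12(\bar\xi,q_x\bar\xi)-S_x(\bar\xi)\Big),
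\]
up to an error of norm $\lesssim M^{-1/4}|\bar\xi|^2+\sum_{x\in\Omega''\cup\Omega_0}(1+|\bar\xi_x|)$. The real part of the total source is exactly $a$. Including the cutoffs, the Jacobians on $\Omega'\setminus\Omega_b$ and the sum over $m$, the $1$-norm is therefore at most
\begin{equation}\label{Eq:Large}
\exp\Big(-\frac{\epsilon_\delta}8|\bar\xi|^2-\sum_{x\in\Omega'}\Re S_x(\bar\xi)+C_\delta R^C|\Omega\cup\Omega_0|\Big).
\end{equation}
Lemma \ref{Lem:Dense} expands $\Theta$ into families of paths. Their norms, weighted by $e^{\delta\cdot\text{size}}$, sum to at most $\exp(\sum_{\Omega'}\Re S_x(\bar\xi)-c_\delta M\sum_{\Omega_b}u_x^2)$. We multiply this with Eq.~\eqref{Eq:Large} and integrate over $\bar\xi$ and the parameters $u_x$. Since $|\bar\xi_x|\ge t_M-1$ on $\Omega\cup\Omega_0$, the result is at most $\exp(-c_\delta t_M^2|\Omega\cup\Omega_0|)$. These bounds also justify all exchanges of sums and integrals, first with an upper cutoff on $u$, which is then removed.

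\emph{Step 3: Polymers.} The \emph{core} of a term consists of $\Omega\cup\Omega_0$, the sites of the pieces (a) and (b), and the cells visited by all paths and their lattice paths. Let $X$ be the union of the $1$-blocks meeting the core. Every rule above has range $CR\ll\Lambda$ around the core. So the terms factorize over the components of $X$, and $m$ is closed on each component separately. Summing the terms with a given polymer $X$ defines an activity for which the claimed identity holds.

A connected set of $k$ cells meets at most $C(1+k/\Lambda)$ blocks. For any fixed $C_1$ this gives $(C_1\Lambda)^{|X|}\le\Lambda^{C\#\text{pieces}}e^{\delta\cdot\text{size}}$, where size refers to all paths in the term. Give each piece (a) the extra weight $\Lambda^CM^{1/5}$, each other piece the weight $\Lambda^CM^{2/5}$, and the paths the weight $e^{\delta\cdot\text{size}}$. By Step 2, the weighted norms of all terms with core in $X$ still sum to at most $e^{|X|}$. There are at most $C^k$ polymers of $k$ blocks containing a given block. For large $C_1$, the terms that are not a single piece (a) thus contribute at most $M^{-2/5}$ to $\|\cdot\|_1$.

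The single pieces (a) in a block $B$ add up to $\sum_{x\in B}h_1(x,t_M\psi(\xi/t_M))$. Each summand differs from $h_1(x,\xi)$ by a function of boundedly many variables, which grows polynomially and vanishes when all of them are below $t_M$. Inserting $\mathfrak b$ and using $a=\frac{\epsilon_\delta}2\bar\xi$ as above represents the difference with $1$-norm at most $e^{-c_\delta t_M^2}$. We include it in $K_1$.
\end{proof}

\section{The Renormalization Group}\label{Sec:RG}
Let $\mathcal A_jh$ be the convolution of $h\in\mathcal H$ with the Gaussian of covariance $(f_j-f_{j+1})\mathcal C$. It only adds to $h^{(0)}$ a linear function of $h^{(2)}$. The size of this function is $\lesssim\Lambda^{-4j}|h^{(2)}|$ for $j\ge2$ and $\lesssim|h^{(2)}|$ for $j=1$. Hence $|\mathcal A_j^{-1}h|_j\le2|h|_j\le2|h|_{j+1}$. We call a polymer \emph{small} if $|X|<64$.

\begin{lem}\label{Lem:Step}
Let $h_j\in\mathcal H$, and let $K_j$ be a symmetric activity on $\Z^4$, invariant under block translations. Assume $|h_j|_j+\|K_j\|_j\le M^{-1/4}$. A local construction yields $\dot h_j\in\mathcal H$ and an activity $K_{j+1}$ of the same kind, with
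\[
|\dot h_j|_j\lesssim\|K_j\|_j,\qquad\|K_{j+1}\|_{j+1}\le\Lambda^{-1/2}\|K_j\|_j+\Lambda^C\big(|h_j|_j+\|K_j\|_j\big)^2 .
\]
For $j<j_*$, the construction and the bounds also apply to activities on $\T$ that agree with $K_j$ on small polymers, with the same $\dot h_j$. There
\[
\mathcal Z_j(h_j+K_j)=\mathcal Z_{j+1}(\mathcal A_jh_j+\dot h_j+K_{j+1}).
\]
\end{lem}
\begin{proof}
\emph{Reblocking.} Split the measure of each small polymer $X$ equally among its blocks $B$, and assign the share $(X,B)$ to the $(j+1)$-block containing $B$. Assign every other polymer to the union of the $(j+1)$-blocks it meets. For a $(j+1)$-polymer $U$, sum over the compatible families whose assigned sets have union $U$. Add their sources and multiply by $\exp\mathcal E_{f_j-f_{j+1}}$. Call the resulting measure $K'(U)$. Polymers assigned to different components are automatically compatible, and $\mathcal E_{f_j-f_{j+1}}$ is additive over components by Lemma \ref{Lem:Stable}. Thus $\mathcal Z_j(h_j+K_j)=\mathcal Z_{j+1}(K')$. The same lemma gives
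\begin{equation}\label{Eq:Weight}
\big|e^{\mathcal E_{f_j-f_{j+1}}(l)}\big|\,w_{j+1}(l)\le\Big(\frac{1+|l|_j/\Lambda}{1+|l|_j}\Big)^{10}w_j(l).
\end{equation}

\emph{Several polymers.} The assigned sets of a family form a connected graph, and none has more blocks than its polymer. Summing over spanning trees, the families of $k$ polymers contribute at most $(C\Lambda^5\|h_j+K_j\|_j)^k$ to $\|K'\|_{j+1}$. Here we use that a polymer which is not small meets at most $16(1+2|X|/\Lambda)\le|X|/2$ larger blocks, which leaves room for the combinatorial factors. The sum over $k\ge2$ gives the quadratic term in the lemma.

\emph{One polymer which is not small.} By the same geometric bound, these contribute at most $\Lambda^4\Lambda^{-32}\|K_j\|_j$.

\emph{One small polymer.} The part $h_j$ gives exactly $\mathcal A_jh_j$. Consider a share $(X,B)$ of $K_j$ and a source $l=(z,m)$ with $t:=|l|_j$. A continuous partition of unity separates the cases $t\ge\sqrt\Lambda$ and $t\le2\sqrt\Lambda$. In the first case Eq.~\eqref{Eq:Weight} gains a factor $C\Lambda^{-5}$.

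In the second case we first remove the vorticity. The form $m$ is closed and supported in a box of side $C\Lambda^j$. Successive summation along the coordinate axes gives $m=\dd n$, where $n$ is valued in $2\pi\sqrt M\Z$, is supported in such a box, and satisfies $\|n\|_{\ell^1}\le C\Lambda^j\|m\|_{\ell^1}$. Thus $n$ and $Qn$, viewed as sources, have size $\lesssim t$ at scale $j$. We apply Eq.~\eqref{Eq:Vortex} at scale $j+1$. Its last factor does not involve the sources of other polymers, by the finite range of $f_{j+1}$, and its modulus is at most $2$ by Eq.~\eqref{Eq:Smooth}. So we may assume that $m=0$ and $|z|_j\lesssim t$.

Write $\langle\cdot\rangle_B$ for the average over $B$. Near $B$, the value of a field minus its average is a combination of its gradients with coefficients of total size $C\Lambda^j$. Applying this successively for $|\alpha|=0,1,2$, we obtain
\[
(z,\xi)=\sum_{|\alpha|\le2}c_\alpha\cdot\langle\nabla^\alpha\xi\rangle_B+(z',\xi),\qquad|c_\alpha|\lesssim\Lambda^{j(2+|\alpha|)}t,
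\]
where $z'$ contains only third derivatives. Hence $|z'|_{j+1}\lesssim\Lambda^{-5}t$. Similarly, for $x\in B$ we have $(z,\xi)=c_0\cdot\xi_x+(z^x,\xi)$ with $|z^x|_{j+1}\lesssim\Lambda^{-3}t$. The functionals $z$ and $c_0\cdot\xi_x$ have size $\lesssim\Lambda^{-2}t$ at scale $j+1$. By Eq.~\eqref{Eq:Cauchy},
\[
e^{(z,\xi)}=\Big\langle1+\sum_{|\alpha|\le2}c_\alpha\cdot\nabla^\alpha\xi+\tfrac12(c_0\cdot\xi)^2\Big\rangle_B+\text{remainder},
\]
where the remainder is represented with $(j+1)$-norm $\lesssim\Lambda^{-5}(1+t)^3$.

We integrate the average over $l$ and sum over $X\supset B$. This defines $\sum_{x\in B}\dot h_j(x,\xi)$. It is independent of $B$ by translation invariance, and symmetric once all choices are averaged over the symmetries. The weight $w_j$ absorbs $\exp\mathcal E_{f_j-f_{j+1}}$ and the powers of $t$, so $|\dot h_j|_j\lesssim\|K_j\|_j$. Each larger block contains $\Lambda^4$ blocks $B$. The remainders, together with the case $t\ge\sqrt\Lambda$, therefore contribute $\lesssim\Lambda^{-1}\|K_j\|_j$.
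\end{proof}

\subsection{Choice of the Counterterm}
We work on $\Z^4$, with the compact convex set of all sequences $(h_j)_{j\ge1}$ satisfying $|h_j|_j\le M^{-3/10}4^{1-j}$. Each sequence determines $Q$ and $K_1$ through Proposition \ref{Prop:Start}. It then determines all $K_j$ and $\dot h_j$ through Lemma \ref{Lem:Step}, and $\|K_j\|_j\le M^{-1/3}4^{1-j}$ by induction. Consequently
\[
(h_j)_{j\ge1}\longmapsto\big(\mathcal A_j^{-1}(h_{j+1}-\dot h_j)\big)_{j\ge1}
\]
maps this set into itself.

The map is continuous in the product topology. Indeed, each $K_j(X)$ is an integral of point masses over an index set that does not depend on the sequence. Its indices are the sets, paths, parameters and Fourier variables of Section \ref{Sec:Large}, and the angles in Eq.~\eqref{Eq:Cauchy}. The position and the coefficient of each point mass are continuous in $h_1,\dots,h_j$. All our estimates were made term by term and hold with the supremum over the sequence inside the integrals, so dominated convergence applies.

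The Schauder-Tychonoff theorem gives a fixed point, that is, a sequence with $h_{j+1}=\mathcal A_jh_j+\dot h_j$. We select one for each $(\tilde\rho,\ell)$ and use it on all tori. By locality, the activities on $\T$ agree with those on $\Z^4$ on small polymers for all $j<j_*$. Hence $\mathcal Z_1(h_1+K_1)=\mathcal Z_{j_*}(h_{j_*}+K_{j_*})$, and the same bounds hold on $\T$. Since $z_0$ is imaginary, Lemma \ref{Lem:Stable} gives $|\mathcal T_{j_*}|\le w_{j_*}$. If $\T$ consists of at most $2^{j_*}$ blocks of scale $j_*$, we conclude that
\begin{equation}\label{Eq:Final}
\mathcal Z_1(h_1+K_1)=e^{(z_0,\mathcal Cz_0)/2}+O(2^{-j_*}),
\end{equation}
uniformly in $N$ and $D$. Appendix \ref{App:Gauss} evaluates the two Gaussian factors. Together with Proposition \ref{Prop:Start} and Eq.~\eqref{Eq:Final}, this gives the following.

\begin{prop}\label{Prop:Z}
For every $(\tilde\rho,\ell)$ there are real numbers $e_*,\mu_*,\sigma,\rho_s$ and a function $E_*(L)=L^3e_*+O(L^{-1})$, with
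\begin{equation}\label{Eq:Values}
\sigma=8\pi\mathfrak a\,(1+O(\delta)),\qquad\rho_s=\tilde\rho\,(1+O(\delta)),
\end{equation}
such that the following holds. Let $L=p\Lambda^{j_*}\ell$, $\beta=p'\Lambda^{j_*}\tau$ and $y\in\frac Lp\Z^3$, with integers $10\le p,p'\le2^{j_*/4}$. Put $v:=\sqrt{2\rho_s\sigma}$ and $N':=N-\tilde\rho L^3$. As $j_*\to\infty$, with $\rho$ fixed and $\beta/L$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{Eq:Z}
Z(N,D)=\frac{e^{-\beta(E_*+\mu_*N')}}{(4\pi\beta\rho_sL)^{3/2}}\prod_{k\in2\pi\Z^3\setminus\{0\}}\frac1{1-e^{-(\beta v|k|-ik\cdot y)/L}}\;\Big[e^{-\frac{\beta\sigma N'^2}{2L^3}-\frac{|D|^2}{4\beta\rho_sL^3}}+o(1)\Big].
\end{equation}
The errors are uniform in all remaining parameters, including $\tilde\rho$, $\ell$, $y$, $N$ and $D$.
\end{prop}

\subsection{Proof of Theorem \ref{Th:Spectrum} and Theorem \ref{Th:Sound}}
Fix $\delta$ so small that $\sigma>4\pi\mathfrak a$ and $\frac12<(\tilde\rho/\rho_s)^{3/2}<\frac32$. Let $\rho_0$ be such that everything above applies to $\rho<\rho_0$. From now on $\rho$ is fixed, and constants may depend on it.

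\emph{The numbers $e_*$ and $\sigma$.} Fix $(\tilde\rho,\ell)$, and take $p=10$, $y=D=0$ and $|N'|\le1$. By Eqs.~\eqref{Eq:Trace} and \eqref{Eq:Z}, the sum $\sum_je^{-\beta(\mathsf E_j-E_*-\mu_*N')}$ is bounded above and below, both for $p'=10$ and for $p'=20$. Hence $\mathsf E_1=E_*+O(1)$. Since $0\le E_{N,L}-\mathsf E_1\le CN/L^2$, we get $e_*=e(\tilde\rho)$.

Next let $\tilde\rho\in(\rho/2,2\rho)$ and $p=p'=10$. Let $N=(\tilde\rho+t)L^3$ be an integer with $|t|\le AL^{-2}$, where $A$ is large. Evaluating $\log Z(N,0)$ once with the density $\tilde\rho$ and once with $\tilde\rho+t$ gives
\[
\big|e(\tilde\rho+t)-e(\tilde\rho)-\mu_*t-\tfrac12\sigma t^2\big|\le CL^{-4}\qquad\text{for }L\ge L_0(A),
\]
with $C$ independent of $A$. These values of $t$ have spacing $L^{-3}$, so by convexity the bound extends to all $|t|\le\frac A2L^{-2}$. Given a small $t$, choose $j_*$ such that $\frac A2\Lambda^{-2}\le|t|L^2\le\frac A2$. The error is then at most $Ct^2/A^2$. As $A$ is arbitrary, the second difference quotients of $e$ converge to $\sigma$, locally uniformly in $\tilde\rho$. Thus $e\in C^2$ and $\sigma=e''(\tilde\rho)$, for every $\ell$. Eq.~\eqref{Eq:Values} holds for arbitrarily small $\delta$ once $\rho$ is small enough, so $e''(\rho)\to8\pi\mathfrak a$ as $\rho\to0$.

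\emph{The spectrum.} Now let $\tilde\rho:=N/L^3\to\rho$. Choose $j_*$ maximal with $x_L:=L/(\sqrt\tau\Lambda^{j_*})\ge2^{j_*/8}$. Every integer $p\in[x_L/2,x_L]$ defines an admissible $\ell=L/(p\Lambda^{j_*})$. For each $t>0$ we can choose $p'$ so that $\beta/L\to t$. Pass to a subsequence along which $(\tilde\rho/\rho_s)^{3/2}\to\vartheta$ and $v\to v_\infty$, and put $\varepsilon_j:=L(\mathsf E_j-E_*)$. For $y=D=0$, Eqs.~\eqref{Eq:Trace} and \eqref{Eq:Z} show that the $\varepsilon_j$ are bounded below and that
\[
\sum_je^{-t\varepsilon_j}\longrightarrow\vartheta\sum_de^{-tv_\infty\lambda^{(d)}}\qquad\text{for all }t>0 .
\]
By the continuity theorem for Laplace transforms, $\sum_j\delta_{\varepsilon_j}\to\vartheta\sum_d\delta_{v_\infty\lambda^{(d)}}$ vaguely. A limit of counting measures has integer masses, and the level $\lambda^{(1)}$ is simple. So $\vartheta$ is an integer in $[\frac12,\frac32]$, that is, $\vartheta=1$. Along the whole sequence we therefore have $\rho_s\to\rho$ and $\varepsilon_d\to c_s\lambda^{(d)}$, where $c_s:=\sqrt{2\rho e''(\rho)}$.

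It remains to pass from $H_{N,L}-P^2/N$ to $H_{N,L}$. Take $y=0$ and $D=Lw$ with $w\in\Z^3$, $|w|\le L$. The Gaussian factors in $D$ in Eqs.~\eqref{Eq:Trace} and \eqref{Eq:Z} are bounded below, and their ratio tends to one. Hence
\[
\sum_je^{-\beta\varepsilon_j/L}\big(1-\cos(w\cdot L\mathsf P_j/N)\big)\longrightarrow0
\]
uniformly in $w$. Since $L\mathsf P_j/N\in[-\pi,\pi)^3$, this forces $L\mathsf P_j/N=o(L^{-1})$ for each fixed $j$. Thus $\mathsf P_j=o(L)$ and $|\mathsf P_j|^2/N=o(L^{-1})$. The eigenvalues of $H_{N,L}$ are the numbers $\mathsf E_j+|\mathsf P_j+Nq|^2/N$ with $q\in\frac{2\pi}L\Z^3$, and those with $q\ne0$ exceed $\mathsf E_1$ by at least $\pi^2N/L^2$. We conclude that
\[
E^{(d)}_{N,L}=E_*+L^{-1}\big(c_s\lambda^{(d)}+o(1)\big),\qquad E_*=L^3e(N/L^3)+O(L^{-1}).
\]
This proves both theorems.\qed

\subsection{Proof of Theorem \ref{Th:Momentum}}
Keep the choices just made. For $y\in\frac Lp\Z^3$ take $D\in Ny+L\Z^3$ with $|D|\le L$. Then $\mathsf P_j\cdot D/N\to0$ for fixed $j$, and the Gaussian factors in $D$ tend to one. The product in Eq.~\eqref{Eq:Z} is the generating function of the energies and momenta of the phonon configurations. Averaging against $e^{-ik\cdot y/L}$ and using $p\to\infty$, we find
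\[
\sum_{j:\;L\mathsf P_j\equiv k\bmod2\pi p}e^{-t\varepsilon_j}\longrightarrow\sum_de^{-tc_s\lambda^{(d)}(k)} .
\]
This is the claim, except that the momenta are known only modulo $2\pi p$.

Fix $\varepsilon_*$ outside the limiting spectrum. Let $\mathcal K$ be the finite set of momenta of phonon configurations with energy below $\varepsilon_*/c_s$. The residue classes of $\mathcal K$ account for all levels below $\varepsilon_*$. The sequence of integers $p$ was arbitrary. So for large $L$ and for \emph{every} integer $p\in[x_L/2,x_L]$, each such level satisfies $L\mathsf P_j\equiv k$ modulo $2\pi p$ for some $k\in\mathcal K$. The number of primes in this interval tends to infinity, and all of them exceed a fixed positive power of $L$. By the pigeonhole principle, one $k$ occurs for arbitrarily many of these primes. Since $L\mathsf P_j=o(L^2)$, this forces $L\mathsf P_j=k$.\qed

\appendix
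\section{Regions of high Density}\label{App:Dense}
The Mayer series is not available where $u$ exceeds $u_*$. There we use the gain in Lemma \ref{Lem:Omega}. We keep the notation of Section \ref{Sec:Large}.

\begin{lem}\label{Lem:Dense}
Let $R_b$ be large, depending only on $V$, and then let $\delta$ be small. Then $\Theta$ is a sum of terms indexed by finite families of paths, and these terms factorize over regions at distance more than $C$. Their $\mathfrak A$-norms, weighted by $e^{\delta\sum|\gamma|}$, add up to at most
\[
\exp\Big(\sum_{x\in\Omega'}\Re S_x(\bar\xi)-c_\delta M\sum_{x\in\Omega_b}u_x^2\Big).
\]
\end{lem}
\begin{proof}
Call an excursion \emph{bad} if it has an endpoint in $\Omega_b$. In $\Xi(u,\eta)$, fix the family $\mathcal B$ of bad excursions and treat it as a single vertex. Division by $\Xi(\tilde u,\eta)$ replaces $\omega$ by the truncated function $\omega^T(\mathcal B,\gamma_1,\dots,\gamma_k)$, where the $\gamma_i$ are not bad. This is the claimed expansion. It factorizes because numerator and denominator do.

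In the proof of Eq.~\eqref{Eq:Tree}, the block containing $\mathcal B$ now gains a factor $2^{-\operatorname{mat}(\mathcal B)}$ by Lemma \ref{Lem:Omega}. The edges inside $\mathcal B$ are independent of the tree edges. Recall that $\delta u_*^2=\sqrt\delta$. By Eq.~\eqref{Eq:Paths}, the trees attached to a step $b$ of $\mathcal B$ sum to at most
\[
\exp\Big(C\big(\delta+\sqrt\delta\,e^{-c\operatorname{dist}(b,\Omega_b^c)}\big)|b|\Big).
\]
Put $\epsilon_x:=\delta+\sqrt\delta\,e^{-c'\operatorname{dist}(x,\Omega_b^c)}$ with $c'$ small. Including all weights, a bad excursion with an endpoint $x\in\Omega_b$ then has an intensity between $M\|u_x\|\|u_{x'}\|\lambda$ and $(1+C\epsilon_xe^{c|\gamma|})$ times this. The sum over $\mathcal B$ is the exponential of the total intensity, times $\E\,2^{-\operatorname{mat}}$ for the Poisson process with this intensity.

At the other endpoint of a short bad excursion, $\|u\|$ equals the value given by $\bar\xi$ up to $O(M^{-1/2})$, or the parameter $u$ itself. We denote these values by $u$ again. Long excursions have weighted mass $O(e^{-cR})$ per site. For the short bad excursions we have
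\[
\int\lambda\,u_xu_{x'}\le\sum_{x\in\Omega_b}u_x^2+\frac12\int\lambda\,(\tilde u_x^2+\tilde u_{x'}^2)-\frac12\int\lambda\,(u_x-u_{x'})^2 .
\]
The first term cancels the prefactor of $\Theta$. The second is part of $\sum_{\Omega'}J_x(\bar\xi)$, because $\tilde u$ vanishes at one endpoint. By Eq.~\eqref{Eq:Positive} it is at most $M^{-1}\sum_{\Omega'}\Re S_x(\bar\xi)+Cu_*^2\sum_{\Omega_b}\epsilon_x$. What remains in the exponent is
\begin{equation}\label{Eq:Balance}
CM\sum_{x\in\Omega_b}\epsilon_x(u_x^2+u_*^2)-\frac M2\int\lambda\,(u_x-u_{x'})^2+\log\E\,2^{-\operatorname{mat}} .
\end{equation}

Consider one cube of $\Omega_b$, and let $U>u_*$ be the maximum of $u$ on it. It contributes at most $CM(\delta R_b^4+\sqrt\delta R_b^3)U^2$ to the first term. Suppose that $u<U/2$ somewhere in the cube. The displacements $e_0$ and $2e_0\pm e_i$ connect the cube, so the second term is below $-c(R_b)MU^2$. This dominates for small $\delta$.

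Suppose instead that $u\ge U/2$ on the whole cube. Let $x$ lie in its central third. The Poisson process contains $\lfloor U^2/u_*^2\rfloor$ independent copies of the process of one-step excursions from $x$ with $|\gamma|\le cR_b$ and intensity $\frac14Mu_*^2\lambda$. Let $\mathfrak e$ be the expected number of edges in one copy. For large $R_b$, Lemma \ref{Lem:Two} and Eq.~\eqref{Eq:Paths} give $\mathfrak e\ge c\sqrt\delta Mu_*^2$, with $c$ independent of $R_b$. Deleting the vertices of a maximum matching leaves no edge. Summing over all matchings with the Mecke formula, and using the Mayer series for the probability, we get
\[
\E\,2^{-\operatorname{mat}}\le e^{\mathfrak e/2}\,\mathbb P(\text{no edge})\le e^{-\mathfrak e/2+C\delta Mu_*^2}\le e^{-c\sqrt\delta Mu_*^2}
\]
for one copy. The matching number is monotone and superadditive over disjoint sets of vertices. So the cube contributes at most $-c\sqrt\delta MR_b^4U^2$ to the last term in Eq.~\eqref{Eq:Balance}. This dominates if $R_b$ is large and $\delta$ is small. In both cases the cube contributes at most $-c_\delta MU^2$ in total.
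\end{proof}

\section{The Gaussian Integral}\label{App:Gauss}
Here we complete the proof of Proposition \ref{Prop:Z}.

\emph{Constant fields.} Restrict $Q$ to constant fields $(r,\sqrt MA)$, let $Q_r$ be its $rr$-entry, and eliminate $r$. By symmetry the Schur complement has the form $\operatorname{diag}(g_0,g,g,g)$. Writing $k=(k_0,\mathbf k)$, we have
\[
\mathcal D(k)=Q_r\big(g_0k_0^2+g|\mathbf k|^2\big)+O(|k|^4).
\]
Define $\sigma:=\ell^3/(\tau Mg_0)$, $\rho_s:=Mg/(2\ell\tau)$ and $\mu_*:=\mu/\tau$. The variances of $A_0$ and $A_i$ are $(M|\T|g_0)^{-1}$ and $(M|\T|g)^{-1}$. Therefore $e^{(z_0,\mathcal Cz_0)/2}$ is the exponential in the bracket of Eq.~\eqref{Eq:Z}.

A constant $A_0$ acts as $\mu\mapsto\mu+iA_0$. So Eq.~\eqref{Eq:Action} gives, up to $O(C_\delta M^{-1/4})$,
\[
g_0=\partial_\mu^2F-\frac{(\partial_\varrho\partial_\mu F)^2}{\partial_\varrho^2F},\qquad g=\int_{0,\,\mathrm{short}}w(\dd\bg)\,\bar\varrho^k\Big(\sum_i(x_i'-x_i)\cdot e_1\Big)^2 .
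\]
Thus $g_0=(-2s^2F_2(0))^{-1}(1+O(\delta))$, and Lemma \ref{Lem:Virial} yields the first part of Eq.~\eqref{Eq:Values}. Successive excursions have independent displacements, and they join to a Brownian motion once the bridges are restored. By Wald's identity each spatial component of a displacement has variance $2\tau/(s\ell^2)$. Hence $Mg=2\nu\tau\ell^{-2}(1+O(\delta))$, which is the second part.

\emph{Normalization.} Let $\vartheta$ be the part of $\sqrt M\theta$ with mean zero. The constant part of $\theta$ and the four holonomies are uniform on the circle. The lifted Haar measure is therefore $(2\pi\sqrt M)^{-|\T|-3}|\T|^{3/2}\,\dd\vartheta\,\dd(\sqrt MA)$. The constant modes contribute $(2\pi)^{5/2}|\T|^{-2}(Q_rg_0g^3)^{-1/2}$, and so
\begin{equation}\label{Eq:ZG}
Z_G=M^{-|\T|/2}\,(2\pi Mg)^{-3/2}\,(|\T|Q_rg_0)^{-1/2}\prod_{k\ne0}\mathcal D(k)^{-1/2}.
\end{equation}
Here $\mathbf k\in\frac{2\pi}T\Z^3$ and $k_0T_0+\mathbf k\cdot y/\ell\in2\pi\Z$.

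\emph{The determinant.} For fixed $\rho$, the polynomials $\mathcal D$ range over a compact family, so the following estimates are uniform. Let $\mathcal I(\mathbf k):=\int\log\mathcal D(k)\frac{\dd k_0}{2\pi}$. We compare $\prod_{k_0}\mathcal D(k)$ with $e^{T_0\mathcal I(\mathbf k)}$. Up to a factor $1+O(e^{-cT_0})$, their ratio is as follows.
\begin{itemize}
\item If $\mathbf k$ is bounded away from $0$, then $\log\mathcal D$ is analytic in a strip and the ratio is $1$.
\item For small $\mathbf k\ne0$, $\mathcal D$ is $|1-e^{ik_0-\varpi}|^2$ times a function without zeros in a fixed strip, where $\varpi=\sqrt{g/g_0}\,|\mathbf k|+O(|\mathbf k|^3)$. The ratio is $|1-e^{-T_0\varpi-i\mathbf k\cdot y/\ell}|^2$.
\item For $\mathbf k=0$ we omit $k_0=0$. Since $\prod_{k_0\ne0}|1-e^{ik_0}|^2=T_0^2$, the ratio is $T_0^2/(Q_rg_0)$.
\end{itemize}
We have $\sqrt{g/g_0}=v\tau/\ell$. Pairing $\mathbf k$ with $-\mathbf k$ and using dominated convergence, the second case produces the infinite product in Eq.~\eqref{Eq:Z}, up to $1+o(1)$. The third case combines with Eq.~\eqref{Eq:ZG} to the prefactor $(2\pi MgTT_0)^{-3/2}=(4\pi\beta\rho_sL)^{-3/2}$. The remaining factors equal $e^{-\beta(E_*+\mu_*N')}$, where
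\[
\tau E_*:=T^3\Big(\mu\nu-\mathfrak c+\tfrac12\log M\Big)+\frac12\sum_{\mathbf k}\mathcal I(\mathbf k).
\]
Finally, $|\partial^\alpha\log\mathcal D|\le C_\alpha|k|^{-|\alpha|}$ for $|\alpha|\ge1$. By a dyadic decomposition, the Fourier coefficients of $\log\mathcal D$ are $O(|x|^{-4})$. Poisson summation gives $\sum_{\mathbf k}\mathcal I(\mathbf k)=T^3\int\log\mathcal D\,\frac{\dd k}{(2\pi)^4}+O(T^{-1})$, and hence $E_*=L^3e_*+O(L^{-1})$.\qed

\end{document}
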